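\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=3cm, right=3cm, top=3cm, bottom=3.5cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{On the number of brake orbits for regular and critical values of the energy: Seifert's conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be a smooth potential on a Riemannian $\R^3$ and let $\Omega$ be a bounded contractible component of $\{U>0\}$. We prove that the system
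\[
\nabla_t\dot u=\nabla U(u)
\]
has at least three periodic orbits of zero energy that oscillate between two points of $\partial\Omega$. The bound is sharp, and is the one conjectured by Seifert in 1948. No convexity, symmetry or nondegeneracy of the orbits is assumed, and $\partial\Omega$ may contain hyperbolic critical points of $U$.
\end{abstract}

\section{Introduction}

Fix a Riemannian metric on $\R^3$ and a potential $U:\R^3\to\R$, both of class $C^\infty$. Let $\Omega$ be a component of $\{U>0\}$, and let $P$ be the set of critical points of $U$ on $\partial\Omega$. Our hypotheses are the following.
\begin{description}
\item[H] $\Omega$ is bounded and has the homology of a point, with coefficients in $\Z_2$.
\item[H$_1$] Every $p\in P$ is hyperbolic, that is, the Hessian of $U$ at $p$ is invertible.
\end{description}
A \emph{brake orbit} is a non-constant solution $u:\R\to\overline\Omega$ of
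\begin{equation}\label{newton}
\nabla_t\dot u=\nabla U(u),\qquad \tfrac12|\dot u|^2-U(u)=0,
\end{equation}
which is at rest at two different times. It is periodic, and runs back and forth between two distinct points of $\partial\Omega\setminus P$. Orbits that differ by a translation of time are identified.

\begin{theorem}\label{main}
Under $\mathbf H$ and $\mathbf H_1$ there are at least three brake orbits.
\end{theorem}

The proof depends on a criterion for the existence of infinitely many orbits. Given a brake orbit $x$ with rest points $x_\pm$, let $x_\pm^k$ be the motion that starts at $x_\pm$ and lasts $k$ half periods. It is a critical point of the action, with free ends and free duration. We call $x$ \emph{maximal} if, at every $x^k_\pm$, the Lyapunov--Schmidt reduction of the action to the kernel of its Hessian has a strict local maximum. This is no condition when the kernel is trivial. Let $j_k^\pm$ be the number of non-positive eigenvalues of the normal variational operator along $x_\pm^k$, with Neumann conditions; see Section~\ref{s:iter}.

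\begin{theorem}\label{crit}
Assume $\mathbf H$ and $\mathbf H_1$. Suppose that a maximal brake orbit satisfies
\begin{equation}\label{growth}
j_k^\pm=2+\lfloor k\rho\rfloor,\qquad k\geq1,
\end{equation}
where $\rho\in[0,1)$ is zero or irrational. Then there are infinitely many brake orbits.
\end{theorem}

Two consequences of Theorem~\ref{main} place it in context.

\begin{corollary}\label{seifert}
Consider a smooth natural system on a three-dimensional manifold, with potential energy $V$. If $\alpha$ is a regular value of $V$ and $\{V\le\alpha\}$ is homeomorphic to a closed ball, there are at least three brake orbits of energy $\alpha$.
\end{corollary}
\begin{proof}
In dimension three such a set is diffeomorphic to a ball. Embed it in $\R^3$, and extend the metric and $U=\alpha-V$.
\end{proof}

Seifert \cite{Se} found one brake orbit in a well homeomorphic to an $n$-ball, and the statement that there are $n$ is known as Seifert's conjecture. Bolotin \cite{Bol} extended the existence of one orbit to all compact regular wells. The bound $n$ is known under pinching conditions \cite{Sz}, and for even convex potentials by Liu and Zhang \cite{LZ}; see also \cite{ZL} for $n=3$. For nondegenerate centrally symmetric systems with an index condition, see \cite{LX}. For a general ball, Giamb\`o, Giannoni and Piccione \cite{GGP15} obtained two orbits.

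A proof of the conjecture for all $n$, at regular energies, is announced in the preprint \cite{GGP20}, and is quoted as established in \cite{LX}. We know of no published version, and we have not been able to reconcile its scheme with the harmonic oscillator. All $n$ orbits are obtained there by minimax over a family of curves of dimension $2n-2$, whereas all but one of the brake orbits of an oscillator can have arbitrarily large Morse index (Section~\ref{s:ex}). We therefore treat the question as open and use nothing from \cite{GGP20}. Critical energies are in any case outside its scope.

\begin{corollary}\label{modes}
Let $V$ be a smooth Morse function on $\R^3$ that tends to $+\infty$ at infinity, and let $x_0$ be a local minimum. For $\alpha>V(x_0)$ let $\Omega_\alpha$ be the component of $\{V<\alpha\}$ containing $x_0$. Then $\overline\Omega_\alpha$ contains three brake orbits of energy $\alpha$ for every $\alpha$ up to, and including, the first value at which $\partial\Omega_\alpha$ meets a critical point.
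\end{corollary}
\begin{proof}
For these values the gradient flow of $V$ contracts $\Omega_\alpha$ to $x_0$.
\end{proof}

Critical energies were studied by Fusco, Gronchi and Novaga \cite{FGN}, from whom we take $\mathbf H_1$. For a well with connected boundary they obtained one periodic orbit, in every dimension, provided that $U$ is even. In dimension three, and under $\mathbf H$, Theorem~\ref{main} removes the symmetry and gives the optimal number. We do not settle the conjecture for $n\geq4$.

The proof has a topological and an analytic part. If there are at most two orbits, we show that every sublevel of the action has one-dimensional relative cohomology, and that one orbit satisfies the hypotheses of Theorem~\ref{crit}. The idea of combining Smith's inequality, a bound on the lifetime of classes and index recurrence is due to \c Cineli, Ginzburg and G\"urel \cite{CGG}, who used it for closed orbits of dynamically convex Reeb flows; see also \cite{Sh,LoZ}. Here the involution is time reversal. An Euler characteristic count and Lemma~\ref{descent} take the place of convexity.

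For $\rho=0$, Theorem~\ref{crit} is a version of Hingston's theorem on degenerate maxima \cite{Hi,Gi,Ma}, and we use her argument, which builds on a homotopy of Bangert \cite{Ba}. The new case is that of irrational $\rho$. A degenerate direction is then coupled to an elliptic one, whose frequency varies along it. If the frequency does not drop too fast, a modified homotopy still works. If it does, the drop itself produces orbits, by a twist argument in the spirit of Birkhoff and Lewis.

\section{Proof of Theorems \ref{main} and \ref{crit}}

Both theorems are proved by contradiction, so \emph{we assume throughout this section that there are finitely many brake orbits}. Cohomology has coefficients in $\Z_2$. We use the Morse theory of isolated critical points as in \cite{Ch}. We also use Borel's localization theorem \cite{AP}: for a compact finite-dimensional pair with an action of $G=\Z_2$, restriction to the fixed set is an isomorphism in equivariant cohomology in all large degrees.

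\subsection{The action functional}

Suppose first that $P=\emptyset$. After a change of the data away from $\overline\Omega$, we have $U<0$ off $\overline\Omega$, while outside a large ball $U=-1$ and the metric is Euclidean. On $W^{1,2}([0,1];\R^3)\times(0,\infty)$ set
\[
\A(u,T)=\frac{K(u)}T+TW(u),\qquad K(u)=\frac12\int_0^1|u'|^2,\quad W(u)=\int_0^1U(u).
\]
We regard $(u,T)$ as a path defined on $[0,T]$, so that $\A=\int_0^T(\frac12|\dot u|^2+U(u))dt$. The critical points are exactly the $x_\pm^k$. They have action $ka_x$, where $a_x>0$ is the action of a half period.

The group $G=\Z_2$ acts by reversing paths. Its fixed set is a copy of the whole space, on which the action is doubled. For odd $k$ it exchanges $x_+^k$ and $x_-^k$. For even $k$ it fixes $x_\pm^k$, which corresponds in this copy to $x_\pm^{k/2}$. We use the complete invariant metric $\int_0^T(|\dot\xi|^2+|\xi|^2)dt+(\delta T/T)^2$, and put
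\[
H(a)=H^*(\{\A<a\},\{\A<0\}),\qquad a>0.
\]
The corresponding equivariant cohomology $H_G(a)$ is a module over $\Z_2[w]$, with $\deg w=1$.

\begin{lemma}\label{basic}
Let $P=\emptyset$.
\begin{enumerate}
\item $\A$ satisfies the Palais--Smale condition at positive levels.
\item For small $a$, the pair defining $H(a)$ and its fixed set have the ordinary and equivariant cohomology of $(\overline\Omega,\partial\Omega)$ with the trivial action.
\item There is $C_0$ such that $H(a')\to H(a)$ vanishes for $a'\geq a+C_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Along a Palais--Smale sequence at level $a>0$ we have $T\partial_T\A\to0$. Hence $\int\frac12|\dot u|^2dt$ and $\int U(u)dt$ both tend to $a/2$. In particular $u$ meets $\Omega$ and $T$ is bounded below. If $T$ is also bounded above, compactness is standard.

Suppose that $T\to\infty$. Testing $d\A$ with $\nabla U(u)$ shows that $\int|\nabla U(u)|^2dt$ is bounded. Let $f$ be the path component of the gradient, so that $\int(|f|^2+|\dot f|^2)dt\to0$, and let $p$ be the momentum minus $\dot f$. The pair $(u,p)$ solves Hamilton's equations with errors $O(|\dot f|)$ in $\dot u$ and $O(|f|+|p||\dot f|+|\dot f|^2)$ in $\dot p$. Thus $p$ is bounded in $L^2$ and in $L^\infty$, and the total variation of $\frac12|p|^2-U(u)$ tends to zero. So does its mean value. At suitable times both $p$ and $\nabla U(u)$ tend to zero, and we get a critical point of $U$ at level zero. This is impossible.

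(ii) For fixed $u$, the sublevels of $\A$ are intervals in $T$. Our pair is therefore homotopy equivalent to $(Z,\{W<0\})$, with $Z=\{KW<a^2/4\}$. Move paths by the flow of $-\nabla U$. Then $\dot W=-\int_0^1|\nabla U(u)|^2$ and $|\dot K|\le CK$. Choose $\eta>0$ so small that $|\nabla U|^2\geq2C\eta$ on $\{|U|\le2\eta\}$.

A path in $Z$ with $0\le W\le\eta$ either stays in $\{|U|\le2\eta\}$ or crosses a layer $\{\eta\le|U|\le2\eta\}$. In the first case $\dot W\le-2C\eta$, and in the second $\dot W\le-c/K$. For small $a$ we have $\dot W\le-2CW$ in both cases. So $W$ and $KW$ do not increase, and at each moment one of them decreases at a definite rate. The flow therefore deforms $Z\cap\{W<\eta\}$ into $\{W<0\}$ in bounded time.

Paths in $Z$ with $W>\eta/8$ have length $O(a)$. We may thus replace $\{W<0\}$ by the invariant set
\[
Z\cap\big(\{W<\eta/4\}\cup\{U(u(\tfrac12))<\eta/2\}\big)
\]
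and excise $\{W\le\eta/8\}\cup\{U(u(\frac12))\le\eta/3\}$. The remaining paths are short, and shrinking them along themselves to their midpoints does not increase $KW$. We are left with the constant paths in $(\{U>\eta/3\},\{\eta/3<U<\eta/2\})$. Every step is equivariant.

(iii) Prolong each path, for a time $t$, with a fixed Euclidean unit velocity. Outside a ball the Lagrangian equals $-\frac12$ along the prolongation, so the action changes by at most $C_0-t/2$. This deforms the inclusion
\[
(\{\A<a\},\{\A<-C_0\})\subset(\{\A<a+C_0\},\{\A<0\})
\]
to a map into $\{\A<0\}$. Finally, $\{\A<-C_0\}\subset\{\A<0\}$ is a homotopy equivalence, because both sets project onto $\{W<0\}$ with intervals as fibers.
\end{proof}

\subsection{Iterates of a brake orbit}\label{s:iter}

We now allow $P\ne\emptyset$. Let $x$ be a brake orbit with $x(0)=x_+$ and half period $T_x$.

\begin{lemma}\label{split}
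The Hessian of $\A$ at $x_\pm^k$ is the direct sum of a nondegenerate tangential form of index $k+1$ and of the normal form
\[
Q(q)=\int(|\dot q|^2-R(t)q\cdot q)\,dt,\qquad q(t)\in\R^2,
\]
taken over the corresponding $k$ half periods with free ends. The matrix $R$ is even and $2T_x$-periodic.
\end{lemma}
\begin{proof}
Near a rest time $t_0$ the orbit is a smooth function of $(t-t_0)^2$ with nonzero derivative. Its trace is thus an immersed arc. Prolong it slightly and use Fermi coordinates $(s,q)$. If $\kappa$ is the curvature vector and $U_0(s)=U(s,0)$, the Lagrangian along the arc is
\[
\tfrac12\dot s^2+U_0(s)-2(\kappa\cdot q)\,e+\tfrac12|\dot q|^2+O(|q|^2),\qquad e=\tfrac12\dot s^2-U_0(s).
\]
The form of the linear term expresses that the arc is traced by a solution of zero energy.

Let $Q_0$ be the Hessian of the one-dimensional problem, and let $\sigma$ be a variation of $(s,T)$. The mixed term of the full Hessian is $-4\int(\kappa\cdot q)\,\delta e(\sigma)dt$. The time change $dt\mapsto(1-\eps f)dt$ gives a variation $\sigma_f$ along which the action has derivative $\int fe\,dt$. Hence $Q_0(\sigma_f,\sigma)=\int f\,\delta e(\sigma)dt$, and $\delta e(\sigma_f)=f\dot s^2$. The substitution $\sigma\mapsto\sigma+\sigma_f$ with $f=2\kappa\cdot q$ removes the mixed term. It leaves $Q_0\oplus Q$, with $R$ a function of $s(t)$.

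A null vector of $Q_0$ gives a Jacobi field with zero initial velocity and zero variation of energy. It vanishes because $U_0'\neq0$ at the rest point, and the condition at the other end then gives $\delta T=0$. So $Q_0$ is nondegenerate, and its index does not change when the well is deformed to $U_0=(1-s^2)/2$. There the cosine modes $0,\dots,k-1$ are negative, the mode $k$ and $\delta T$ span a plane of signature $(1,1)$, and all other modes are positive.
\end{proof}

Let $i_k^\pm$ and $\nu_k^\pm\le2$ be the index and the nullity of $Q$, so that $j_k^\pm=i_k^\pm+\nu_k^\pm$. For odd $k$ the sign is irrelevant. Let $\Lambda(\theta)$ be the index of $Q$ on complex functions with $q(t+2T_x)=e^{2\pi i\theta}q(t)$. We call $\theta$ an \emph{exponent} if $e^{2\pi i\theta}$ is one of the four Floquet multipliers of $\ddot q+Rq=0$. By \cite{Bo}, $\Lambda$ is lower semicontinuous and locally constant off the exponents, and at an exponent it jumps by at most the multiplicity.

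Extend a function on $k$ half periods evenly, and decompose the extension under translation by $2T_x$. Reflection exchanges the components $\theta$ and $-\theta$. This gives the Bott-type formula (compare \cite{LZ})
\begin{equation}\label{bott}
i_k^\pm=\sum_{0<m<k/2}\Lambda(m/k)+\begin{cases}i_1,&k\text{ odd},\\ i_2^\pm,&k\text{ even}.\end{cases}
\end{equation}
The same formula holds for nullities. In particular $j_k^+-j_k^-$ is the same for all even $k$, and $i_k^\pm=k\tau_x+O(1)$ with $\tau_x=\int_0^{1/2}\Lambda\ge0$.

Fix an even common denominator $N$ of the rational exponents of all brake orbits. By the \emph{reduced function} of $x_\pm^k$ we mean the Lyapunov--Schmidt reduction of $\A$.

\begin{lemma}\label{iter}
\begin{enumerate}
\item $j_k^\pm\le k\tau_x+2$.
\item $\tau_x=0$ if and only if $i_1=0$. In that case $i_k^\pm=0$ and $\nu_k^\pm=\nu_1$ for all $k$.
\item If $l$ divides $k$, the reduced function of $x_\pm^l$ is, up to a positive factor, a restriction of that of $x_\pm^k$. The two agree up to this factor when the nullities agree, and in particular when $l=\gcd(k,N)$.
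\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $l$ copies, alternately reflected, of a space of dimension $j_k^\pm$ on which $Q\le0$. Joining them continuously imposes $2(l-1)$ conditions, so $j_{lk}^\pm\ge l(j_k^\pm-2)$. Now let $l\to\infty$.

(ii) If $i_1>0$, then $\Lambda>0$ near $0$. If $i_1=0$, then $Q$ is non-negative on each half period, so a null vector restricts to a null vector on each of them.

(iii) This is the argument of Gromoll and Meyer \cite{GM}. In the coordinates $(u,\log T)$, iteration by reflection is an affine isometry for the $L^2\oplus\R$ product, and it multiplies $\A$ by $k/l$. At an iterated path $d\A$ vanishes on the orthogonal complement of the iterated variations. The reduced function is the restriction of $\A$ to the manifold where $d\A$ vanishes on the orthogonal complement of the kernel. Iteration therefore maps this manifold for $x_\pm^l$ into the one for $x_\pm^k$.
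\end{proof}

Let $\CC(x_\pm^k)$ be the local cohomology, or critical group, of $x_\pm^k$. The reduced function has at most two variables, so $\CC(x_\pm^k)$ is concentrated in a single degree, between $k+1+i_k^\pm$ and $k+1+j_k^\pm$. It is nonzero in the first of these degrees exactly when the reduced function has a minimum, and in the last exactly when it has a maximum. In both cases it is one-dimensional.

Let $\Sp=\{ka_x\}$ be the set of critical values, and let $\CC(a)$ be the sum of the $\CC(x_\pm^k)$ with $ka_x=a$. The next proposition collects what we need and extends it to critical energies.

\begin{proposition}\label{axioms}
There are finite-dimensional graded spaces $H(a)$, for $a\in(0,\infty)\setminus\Sp$, with actions of $G$ and compatible maps $H(a')\to H(a)$ for $a<a'$. These maps are isomorphisms if $[a,a']\cap\Sp=\emptyset$. Moreover:
\begin{enumerate}
\item $H(0+)$ is one-dimensional, of degree $3$, and $H(a')\to H(a)$ vanishes for $a'\ge a+C_0$.
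\item There are $G$-equivariant exact sequences
\[
\cdots\to H^{d-1}(a-)\to\CC^d(a)\to H^d(a+)\to H^d(a-)\to\cdots.
\]
\item There are finitely generated $\Z_2[w]$-modules $H_G(a)$ with the analogous exact sequences, related to \textup{(ii)} by Gysin sequences. After inverting $w$, the sequence at level $a$ becomes the sequence \textup{(ii)} at level $a/2$, tensored with $\Z_2[w,w^{-1}]$. The summand of $x_\pm^k$ corresponds to that of $x_\pm^{k/2}$ for even $k$, and to zero for odd $k$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $P=\emptyset$ this follows from Lemma~\ref{basic}, $\mathbf H$ and Lefschetz duality. Localization holds for small $a$ by Lemma~\ref{basic}. It holds at each critical point by the equivariant splitting lemma, and hence at every level by the five lemma.

Let $P\ne\emptyset$. No $p\in P$ is a local minimum of $U$, since a small sphere about $p$ would not bound in $\Omega$. Let $\psi\ge0$ equal $1$ near $P$ and vanish near the brake orbits. For small $\eps>0$, the potential $U_\eps=U-\eps\psi$ has the regular well $\Omega\cap\{U_\eps>0\}$, which is homotopy equivalent to $\Omega$. We claim that its \emph{new} critical points, those other than the $x_\pm^k$, have index tending to infinity as $\eps\to0$, if their action remains bounded.

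Take such a sequence. Then $\int|\dot u|^2dt$ is bounded. Suppose that the durations tend to infinity. There are then arbitrarily many disjoint time intervals, of any prescribed length, on which $u$ converges in $C^1$ to a point of $P$. The Hessian of $U$ has a negative eigenvalue there. Each sufficiently long interval thus supports a negative variation, as claimed.

If instead the durations are bounded, a subsequence converges to a solution at rest at both ends. The paths cannot shrink to a point. Indeed, near a regular boundary point $U_\eps(u(t))$ is strictly convex. Near $p\in P$ use normal coordinates, and let $u^+$ be the component of $u$ in the positive space of the Hessian. Then $|u|+|\dot u|\le C|u^+|$, so $|u^+|^2$ is strictly convex. In both cases $u$ cannot be at rest twice. The limit is therefore some $x_\pm^k$. But then the paths avoid the support of $\psi$ and are not new.

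A small invariant perturbation makes the new critical points nondegenerate \cite{MP,Wa}. As $\eps\to0$ they cease to affect ordinary or equivariant cohomology in any given degree. The same holds on the fixed set, since half of a new critical point is new. The constant $C_0$ can be chosen independent of $\eps$. In each degree the groups have bounded dimension, and we define $H(a)$, $H_G(a)$ and all maps as their limits along an ultrafilter. The degree from which localization holds is determined by the old critical points, so (iii) also passes to the limit.
\end{proof}

\subsection{Systems with at most two brake orbits}

Put $b(a)=\dim H(a)$. The module $H_G(a)$ has rank $b(a/2)$, so the Gysin sequence gives Smith's inequality
\begin{equation}\label{smith}
b(a)\ge b(a/2).
\end{equation}
In particular $b\ge1$. We call $a$ \emph{formal} if equality holds. Then $H_G(a)$ is free and maps onto $H(a)$, so $G$ acts trivially on $H(a)$.

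Let $B(x_\pm^k)$ be the image of $\CC(x_\pm^k)$ in $H(ka_x+)$. In the next lemma the signs can be exchanged.

\begin{lemma}\label{descent}
Suppose that $ka_x+$ is formal. If $k$ is odd, then $B(x_+^k)=B(x_-^k)$. If $k$ is even and $\dim\CC(x_+^k)=1$, the following hold.
\begin{enumerate}
\item If $B(x_+^{k/2})=0$, then $B(x_+^k)=0$.
\item If $B(x_+^{k/2})\subset B(x_-^{k/2})$, and $\CC(x_-^k)$ vanishes above the degree of $\CC(x_+^k)$, then $B(x_+^k)\subset B(x_-^k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For odd $k$, the group $G$ exchanges the two images and acts trivially.

Let $k$ be even. The equivariant local cohomology $\CC_G(x_+^k)$ is free on one generator $e$. It localizes to $w^ie'$, where $e'$ spans $\CC(x_+^{k/2})$. By hypothesis there is $f'\in\CC(x_-^{k/2})$, of the same degree, such that $e'+f'$ maps to zero. In case (i) we take $f'=0$ and put $f=0$. In case (ii), the Gysin sequence shows that multiplication by $w$ is onto in $\CC_G(x_-^k)$ from the degree of $e$ upward. So $w^if'$ is the localization of some $f\in\CC_G(x_-^k)$.

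The image of $e+f$ in $H_G(ka_x+)$ is torsion, hence zero. Reduce modulo $w$.
\end{proof}

Call $x$ \emph{minimal} if $\CC^2(x_\pm^1)\ne0$. By Lemma~\ref{iter}, every $\CC(x_\pm^k)$ is then one-dimensional, of degree $k+1$. Suppose that $x$ is minimal, or that the reduced function of $x_+^N$ has a maximum and $j_N^-\le j_N^+$. In both cases Lemma~\ref{descent}(ii) applies at every doubling, and by induction
\begin{equation}\label{desc}
B(x_+^k)\subset B(x_-^k),\quad\text{provided that $2^{-i}ka_x+$ is formal whenever $2^i$ divides $k$.}
\end{equation}

\begin{lemma}\label{rankone}
If there are at most two brake orbits, then $b\equiv1$. Moreover one orbit $x$ is maximal and has $j_k^+=j_k^-$ for all $k$. If $\tau_x=0$, then $j_k^\pm=2$.
\end{lemma}
\begin{proof}
1. By Lemma~\ref{iter} the dimensions of the local groups are bounded. Proposition~\ref{axioms} then shows that $b$ is bounded; let $\bar b$ be its maximum. Put $\sigma_x=(1+\tau_x)/a_x$. By the same proposition, each degree of $H(a)$ lies within a fixed constant of $\sigma_xa$ for some $x$.

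Choose $L$ large and then $\eps$ small. We claim that there are an integer $J$, arbitrarily large levels $A$, multiples $k_x$ of $N$ and even integers $d_x$ with these properties:
\begin{itemize}
\item[(a)] $|k_xa_x-A|<\eps$ and $|k_x(1+\tau_x)-d_x|<\eps$;
\item[(b)] $\CC^{d+d_x}(x_\pm^{k_x+k})\cong\CC^d(x_\pm^k)$ for $1\le k\le L/a_x+1$;
\item[(c)] $2^J$ does not divide $k_x+k$ for $0\le k\le L/a_x+1$;
\item[(d)] if $|a-A|\le2L$ and $a\notin\Sp$, then $b(a)=\bar b$, and $2^{-i}a$ is formal for $0\le i\le J$.
\end{itemize}
The sum in (\ref{bott}) is an integer combination of $1$, $\lfloor k\theta\rfloor$ and $\lceil k\theta\rceil$, where $\theta$ runs over the exponents and $\frac12$. Hence (a) and (b) hold when all the numbers $A/(2Na_x)$ and $A\theta/(2a_x)$ are close enough to integers. Fix one such $A$, and choose $J$ satisfying (c). We may add to $A$ any $A_1>0$ for which the numbers $A_1/(2^JNa_x)$ and $A_1\theta/(2a_x)$ are sufficiently close to integers. Such $A_1$ occur with bounded gaps. On the other hand $b=\bar b$ on some interval, and by (\ref{smith}) on all its dilates by powers of two. Placing $A$ near the middle of a large dilate gives (d).

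2. Put $A'=A+\eps$, and let $\chi(a)$ be the Euler characteristic of $H(a)$. By (a) and (b), the difference $\chi(A+a)-\chi(a)$ takes one and the same value at all $a\in[\eps,L]$ whose distance from $\Sp$ exceeds $\eps$. We choose $L$ and $\eps$ so that the bounded function $\chi$ attains its global maximum and its global minimum at such points. The common value must then be zero. Therefore $\chi(A')=\chi(0+)=-1$.

3. Suppose that $H^d(A')\neq0$. By Proposition~\ref{axioms}, $d$ is the degree of some $\CC(x_\pm^k)$ at a level in $[A'-C_0,A']$. Lemma~\ref{iter}(i) gives $d\le d_x+3$, with equality only for $k=k_x$. Likewise $d+1$ is the degree of an iterate of some orbit $x'$ at a level in $[A',A'+C_0]$. By (b), $d+1\ge d_{x'}+2$. For large $A$ this forces $\sigma_x=\sigma_{x'}$, and hence $d_x=d_{x'}$.

So $H(A')$ lies in the degrees $d_x+i$, with $i=1,2,3$. Let $b_i$ be its total dimension in the degrees $d_x+i$. Step 2 gives $b_1-b_2+b_3=1$, so that
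\begin{equation}\label{count}
\bar b=2(b_1+b_3)-1.
\end{equation}

The number $b_3$ is at most the sum over $x$ of the dimensions of $B(x_+^{k_x})+B(x_-^{k_x})$ in degree $d_x+3$. Suppose that $B(x_+^{k_x})\neq0$ in this degree. By Lemma~\ref{iter}(i) we have $k_x+1+j_{k_x}^+=d_x+3$, the reduced function has a maximum, and $j_{k_x}^-\le j_{k_x}^+$. By (\ref{desc}), $\CC(x_-^{k_x})$ is also nonzero in this degree. Thus $x$ is maximal, $j_k^+=j_k^-$ for all $k$, and $x$ contributes exactly one.

The number $b_1$ is at most the sum of the ranks of the maps $H^{d_x+1}(a-)\to\CC^{d_x+2}(a)$, for $a\in[A',A'+C_0]$. By (b), only the odd iterates $x_\pm^{k_x+1}$ of minimal orbits occur in the target. The image consists of $G$-invariant classes, so each minimal orbit contributes at most one. A minimal orbit does not contribute to $b_3$. Hence $b_1+b_3\le2$.

4. Suppose that $b_1+b_3=2$, so that $\bar b=3$. Then, for each orbit and each $k$, the two groups $\CC(x_\pm^k)$ are one-dimensional and have the same degree. At the levels in $[A',A+L]$ their joint image has dimension at most one, by (\ref{desc}). It has dimension exactly one because $b$ is constant there, even when both orbits occur at the same level. Each such pair therefore raises the degree of one class of $H(a)$ by one.

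For a slope $\sigma$, let $b_\sigma$ count the classes of degree $\sigma a+O(1)$. It is constant on this interval, since different slopes give widely separated degrees. Comparing the sums of these degrees at $A'$ and at $A+L$, we get
\[
b_\sigma\,\sigma L\le\sum_{\sigma_x=\sigma}L/a_x+O(1),
\]
with an error independent of $L$. As $1/a_x\le\sigma_x$ and $L$ is large, $b_\sigma$ is at most the number of orbits of slope $\sigma$. So $\bar b\le2$, a contradiction.

By (\ref{count}), $b_1+b_3=1$ and $\bar b=1$. No orbit is minimal: $H^1(a)$ always vanishes, so such an orbit would give $\dim H^2(a_x+)\ge2$. Thus $b_3=1$, and Step 3 provides the orbit $x$. If $\tau_x=0$, then $d_x=k_x$ and $j_{k_x}^\pm=2$. Lemma~\ref{iter}(ii) gives the last assertion.
\end{proof}

\begin{lemma}\label{reduction}
If there are at most two brake orbits, one of them satisfies the hypotheses of Theorem~\ref{crit}.
\end{lemma}
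\begin{proof}
Every level is now formal. Let $D(a)$ be the degree of $H(a)$. Each $\CC(a)$ is either zero or two-dimensional, with degrees $D(a-)+1$ and $D(a+)$. Let $x$ be the orbit of Lemma~\ref{rankone}. At each $ka_x$ the function $D$ jumps by one, and the other orbit $x'$ contributes nothing to $\CC(ka_x)$. If there is no other orbit, then $\tau_x=0$ and we are done.

Let $c_k$ be the jump of $D$ due to $x'^k_\pm$, with $c_k=0$ if both local groups vanish. We claim that $c_k$ depends only on $\gcd(k,N)$. This is true of the dimensions of the two groups and of the difference of their degrees. If the two generators have the same degree, then $c_k=1$. Otherwise both groups are one-dimensional, and $c_k$ is determined by which of the spaces $B(x'^k_\pm)$ vanishes. By localization, the groups are also one-dimensional for all integers $k/2^i$. Start from the odd part of $k$, double repeatedly, and apply Lemma~\ref{descent}. The two images agree until the degrees first differ. The image of higher degree then vanishes, and the image with that sign vanishes at all later doublings. This proves the claim.

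Let $\bar c$ be the mean of $c_k$, and put $\varphi(s)=\sum_{k\le s}c_k-\bar cs$. Then $\varphi$ is $N$-periodic. Since $c_{N-k}=c_k$, we have
\begin{equation}\label{sym}
\varphi(s)+\varphi(N-s)=-c_N,\qquad s\notin\Z.
\end{equation}
Moreover, with braces denoting the fractional part,
\[
D(a)=3+\sigma a-\{a/a_x\}+\varphi(a/a_{x'}),\qquad\sigma=\frac1{a_x}+\frac{\bar c}{a_{x'}}.
\]
Evaluating at $ka_x+$ gives $\sigma=\sigma_x$, that is, $\tau_x=\bar c\,a_x/a_{x'}$. If $\bar c=0$, then $x$ satisfies (\ref{growth}) with $\rho=0$. Otherwise infinitely many iterates of $x'$ contribute, so $\sigma_{x'}=\sigma$. Lemma~\ref{iter}(i) then yields
\begin{equation}\label{upper}
D(a)\le3+\sigma a.
\end{equation}

Suppose that $a_x/a_{x'}$ is rational. Enlarge $N$ so that $Na_{x'}$ is a multiple of $a_x$. Then $\CC(x'^N_\pm)=0$ and $c_N=0$. By (\ref{sym}), the values of $D(a)-3-\sigma a$ at $a$ and at $Na_{x'}-a$ add up to $-1$. With (\ref{upper}) this gives $D(a)=3+\lfloor\sigma a\rfloor$ almost everywhere. The first jump occurs at $1/\sigma<a_x$, so $1/\sigma=ka_{x'}$ for some $k$. Since $\sigma a_{x'}=1+\tau_{x'}$, we get $k=1$ and $\tau_{x'}=0$. By Lemma~\ref{iter} all iterates of $x'$ then have nonzero local cohomology, a contradiction.

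So $a_x/a_{x'}$ is irrational. By density, (\ref{upper}) implies $\varphi\le0$. As $\varphi\not\equiv0$, (\ref{sym}) gives $c_N>0$. Hence, say, $B(x'^N_+)\neq0$, in the degree $D(Na_{x'}+)>2+N(1+\tau_{x'})$. This is the largest degree allowed by Lemma~\ref{iter}(i). As in Step 3 above, (\ref{desc}) shows that $x'$ is maximal, with $j_k^+=j_k^-$. Thus $c_k\equiv1$ and
\[
D(a)=3+\lfloor a/a_x\rfloor+\lfloor a/a_{x'}\rfloor.
\]
The two orbits now play the same role, and we may assume that $\rho=a_x/a_{x'}<1$. For $x$, the identity $k+1+j_k^\pm=D(ka_x+)$ is (\ref{growth}).
\end{proof}

\subsection{Discrete action near a maximal orbit}

It remains to prove Theorem~\ref{crit}. Let $x$ satisfy its hypotheses. Note that $\tau_x=\rho$.

\begin{lemma}\label{linear}
With Dirichlet conditions on $[0,2T_x]$, the form $Q$ is nondegenerate and has index $\lfloor2\rho\rfloor$. If $\rho=0$, then $\nu_k^\pm\equiv2$. If $\rho$ is irrational, then $\nu_k^\pm\equiv1$ and the multipliers are $1,1,e^{\pm2\pi i\rho}$.
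\end{lemma}
\begin{proof}
If $\rho=0$, then $Q\ge0$ with free ends, by Lemma~\ref{iter}(ii). A Dirichlet null vector would then also satisfy Neumann conditions, and so vanish.

Let $\rho$ be irrational. On $(0,\frac12)$, off the exponents, write $\Lambda=\sum\gamma_l\mathbf 1_{(0,\theta_l)}$ with $0<\theta_l\le\frac12$. For $k$ prime to $N$, (\ref{bott}) and (\ref{growth}) give $\lfloor k\rho\rfloor=\sum\gamma_l\lfloor k\theta_l\rfloor$. Take a multiple $k_0$ of $N$ with $k_0\rho$ and all $k_0\theta_l$ close to integers. Subtracting the identities for $k=k_0\pm1$, we get $\Lambda(0+)=\sum\gamma_l=1$. Hence $i_1\le1$ and $\nu_1\ge1$, so $1$ is a multiplier, necessarily of even multiplicity.

Since $\tau_x$ is irrational, the other two multipliers are $e^{\pm2\pi i\theta}$ with $\theta\in(0,\frac12)$ irrational, and $\Lambda$ equals $0$ or $2$ on $(\theta,\frac12)$. Thus $\rho=\theta$ or $\rho=1-\theta$. The initial data of Neumann null vectors form an isotropic subspace of the generalized eigenspace of $1$, which is a symplectic plane. So $\nu_k^\pm=1$.

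The Dirichlet form on one half period is positive definite, for otherwise $j_k^\pm\ge k$ for all $k$. The Dirichlet form on $[0,2T_x]$ is the sum of this form and of the mixed form, with a Dirichlet condition at $0$ and a free end at $T_x$. The latter is nondegenerate because $-1$ is not a multiplier, and its index is $j_2^--j_1=\lfloor2\rho\rfloor$.
\end{proof}

Consider paths near $x_+^2$ whose end points have prescribed normal coordinates $q,q'$. By Lemmas~\ref{split} and \ref{linear}, $\A$ has a unique critical point among them, which is nondegenerate of index $3+\lfloor2\rho\rfloor$. Denote its action by $2a_x+h(q,q')$. The function $h$ is smooth and symmetric, and its reduced function at $0$ is that of $x_+^2$. Set
\[
F_n(q_0,\dots,q_n)=\sum_{l=1}^nh(q_{l-1},q_l).
\]
Splitting variations into piecewise Jacobi fields and Dirichlet parts shows that the index plus the nullity of $F_n$ at $0$ is
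\begin{equation}\label{mu}
\mu_n=j_{2n}^+-n\lfloor2\rho\rfloor=2+\lfloor n\{2\rho\}\rfloor.
\end{equation}

A critical point of $F_n$ with small entries gives a brake orbit. Indeed, each piece has zero energy and zero tangential momentum at its ends, and consecutive pieces have the same normal position and momentum. Since $\partial_sU\ne0$ at $x_+$, they also have the same coordinate $s$. The whole momentum vanishes at the first and last points. As there are finitely many brake orbits, it follows that
\begin{equation}\label{isolated}
\text{no $F_n$ has a critical point with $q_0\neq0$ and $\max|q_l|\le\eps_*$,}
\end{equation}
for some $\eps_*>0$ independent of $n$.

There are $\eps_0>0$ and a set $\mathcal N$ of positive integers, with bounded gaps, such that
\[
(2na_x,2na_x+\eps_0]\cap\Sp=\emptyset,\qquad n\in\mathcal N,
\]
and also $\operatorname{dist}(2n\rho,\Z)\ge\eps_0$ if $\rho\neq0$. It suffices to take $2(n-1)\rho$ and all $2(n-1)a_x/a_{x'}$ close to integers, and equal to integers when the ratio is rational.

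\begin{lemma}\label{filling}
There is $\eps_1>0$ with the following property. Let $n\in\mathcal N$, and let $\mathcal D$ be a compact convex neighborhood of $0$ in $\R^{\mu_n}$. Then there is no continuous map $f:\mathcal D\times[0,1]\to\{\max|q_l|\le\eps_1\}$ such that
\begin{enumerate}
\item $f(0,0)=0$, and $f(\cdot,0)$ is a smooth immersion near $0$;
\item $F_n\circ f\le\eps_1$;
\item $F_n\circ f<0$ on the boundary of $\mathcal D\times[0,1]$, except at $(0,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a negative space of dimension $3+\lfloor2\rho\rfloor$ for the problem defining $h$. After a small perturbation it consists of smooth variations and maps onto the two tangential end values. Adding these variations to the critical path gives a smooth family of paths. The coordinates $s$ of their ends are shifted by prescribed small amounts $e,e'$, and their action is at most
\[
2a_x+h(q,q')-c(e^2+e'^2+|v|^2),\qquad v\in\R^{1+\lfloor2\rho\rfloor}.
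\]
Concatenate $n$ such paths. Take as free parameters all the $v$, the initial shift of each piece and the final shift of the last one. The other shifts are determined by continuity. Let $\mathbf v$ be the vector of free parameters. On a Euclidean ball $|\mathbf v|\le\eps_2$, with $\eps_2$ independent of $n$, we obtain paths with
\[
\A\le2na_x+F_n(q_0,\dots,q_n)-c|\mathbf v|^2.
\]

Take $\eps_1<\min\{c\eps_2^2,\eps_0\}$ small, and suppose that $f$ exists. Composing with $f(\cdot,0)$ gives a disk of paths of dimension $2n+1+j_{2n}^+$, which is the index plus the nullity of $x_+^{2n}$. On this disk $\A<2na_x$ except at the center. The disk is differentiable at its center, because corners of size $O(\eps)$ displaced by a time $O(\eps)$ contribute $O(\eps^{3/2})$ in $W^{1,2}$. Its differential is injective: the last inequality shows that a vector in the kernel has $\mathbf v=0$, and the normal coordinates of the junctions determine the rest.

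The disk is therefore transverse to the positive space of the Hessian, and represents the generator of the local homology of $x_+^{2n}$. But $f$ makes this class a boundary in $(\{\A\le2na_x+\eps_1\},\{\A<2na_x\})$. This is impossible, since there is no critical value in between. If $P\ne\emptyset$, we argue with the potential $U_\eps$ of Proposition~\ref{axioms}, whose new critical points have too large an index to affect this class.
\end{proof}

We shall use the functions
\[
\psi_l(t)=\min\{1,\max\{0,3l/n-3+2t\}\},\qquad0\le t\le1.
\]
They vanish if $t=0$ or $l\le n/3$, and $\psi_l(1)=1$ for $l\ge2n/3$.

\begin{proof}[Proof of Theorem \ref{crit} for $\rho=0$]
The kernel of the Hessian of $h$ is the diagonal. By symmetry the reduced function is $h(q,q)=-V(q)$, with $V>0$ off the origin, and
\[
h(q,q')\le C|q-q'|^2-\tfrac12\big(V(q)+V(q')\big).
\]
Let $\mathcal D\subset\R^2$ be a small disk, fix $q_*\in\partial\mathcal D$, and put $f(q,t)_l=q+\psi_l(t)(q_*-q)$. The first term contributes $O(1/n)$ to $F_n\circ f$, and nothing if $t=0$. If $t=1$ or $q\in\partial\mathcal D$, a third of the points lie on $\partial\mathcal D$. For large $n\in\mathcal N$ this contradicts Lemma~\ref{filling}.
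\end{proof}

\subsection{The irrational case}

Now let $\rho$ be irrational, and put $\theta_0=2\pi\rho$. The kernel of the Hessian of $h$ is a line in the diagonal. By the splitting lemma there are coordinates $q=(\xi,\tilde y)$ with $h(q,q)=\pm\xi^2-V(\tilde y)$. Here $-V$ is the reduced function, which has an isolated degenerate maximum. So
\[
V(y)=O(y^4),\qquad yV'(y)>0\quad\text{for small }y\ne0.
\]
Write $h=h_0-\frac12(V(\tilde y)+V(\tilde y'))$. Then $h_0$ vanishes, with its differential, along the curve $\{\xi=\xi'=0,\ \tilde y=\tilde y'\}$.

At a point of this curve the quadratic part of $h_0$ is $\Gamma(q'-q)\pm\frac14(\xi+\xi')^2$, for a quadratic form $\Gamma$ depending on the point. The corresponding multipliers $\lambda$ are determined by
\[
(2-\varsigma)\big[(2-\varsigma)\det\Gamma\pm\tfrac14(2+\varsigma)\Gamma_{22}\big]=0,\qquad\varsigma=\lambda+\lambda^{-1}.
\]
At the origin the roots are $2$ and $2\cos\theta_0$, so $\Gamma_{22}\ne0$. We diagonalize $\Gamma$ by a substitution $\tilde y=y+c(y)\xi$, and rescale $\xi$ by a function of $y$. This gives
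\begin{equation}\label{quad}
h_0=\frac{(\xi^2+\xi'^2)\cos\theta(y)-2\xi\xi'}{2\sin\theta(y)}+\Gamma_{22}(y)(y'-y)^2+O\big((|\xi|+|\xi'|+|y'-y|)^3\big),
\end{equation}
with $\theta$ smooth and $\theta(0)=\theta_0$.

The sign of the first term is fixed by (\ref{mu}). The form it contributes to $F_n$ is diagonal in the modes $\xi_l=\cos(\pi ml/n)$, $0\le m\le n$. With the sign in (\ref{quad}) there are $1+\lfloor n\{2\rho\}\rfloor$ negative modes. With the opposite sign $\mu_n/n$ would tend to $1-\{2\rho\}$ or to $2-\{2\rho\}$, which is impossible for irrational $\rho$.

Let $C_1$ be a large constant. For each small $\delta>0$ we can choose $r_\pm>0$, tending to zero with $\delta$, such that
\begin{equation}\label{scale}
V(r_+)=V(-r_-)=E,\qquad E=C_1r^2\delta^2,\qquad r=r_++r_-.
\end{equation}
Put $Y=[-r_--r\delta^{1/3},\,r_++r\delta^{1/3}]$. The next two lemmas contradict each other.

\begin{lemma}\label{drop}
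If $C_1$ is large enough, then $\min_Y\theta<\theta_0-10\delta$ for all small $\delta$.
\end{lemma}
\begin{proof}
1. We first remove the cubic terms in $\xi$. Divide $\xi$ by $|\sin\theta(y)|^{1/2}$, and let $\kappa$ be the sign of $\sin\theta_0$. Extend all sequences evenly at both ends, and give the end terms of sums over sites the weight $\frac12$. Up to errors bounded by $C\sum(\xi_l^4+|y_l-y_{l-1}|^2)$, the sum of the terms $h_0$ equals
\[
\kappa\Big(\sum\xi_l^2\cos\theta(y_l)-\sum\xi_{l-1}\xi_l\Big)
\]
plus a combination of $\Sigma_1=\sum\xi_l^3$ and $\Sigma_2=\sum\xi_l^2(\xi_{l-1}+\xi_{l+1})$. The coefficients stand inside the sums and depend smoothly on $y_l$. Shifting the index of a coefficient only adds errors of the same kind.

Substitute $\xi_l=\eta_l+R_l$, with $R_l$ quadratic in $\eta_{l-1},\eta_l,\eta_{l+1}$. This adds $-\kappa\sum(\eta_{l-1}+\eta_{l+1}-\varsigma\eta_l)R_l$ to the cubic part, where $\varsigma=2\cos\theta(y_l)$. Put $\Sigma_3=\sum\eta_{l-1}\eta_l\eta_{l+1}$ and $\Sigma_4=\sum\eta_{l-1}\eta_{l+1}(\eta_{l-1}+\eta_{l+1})$. The four choices
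\[
R_l=\eta_l^2,\qquad\eta_l(\eta_{l-1}+\eta_{l+1}),\qquad\eta_{l-1}\eta_{l+1},\qquad\eta_{l-1}^2+\eta_{l+1}^2
\]
give, up to the factor $-\kappa$,
\[
\Sigma_2-\varsigma\Sigma_1,\qquad(1-\varsigma)\Sigma_2+2\Sigma_3,\qquad\Sigma_4-\varsigma\Sigma_3,\qquad2\Sigma_1-\varsigma\Sigma_2+\Sigma_4.
\]
The determinant of this system is $\pm(\varsigma+1)(\varsigma-2)^2\ne0$. So a suitable combination, with coefficients smooth in $y_l$, cancels the cubic part.

2. Suppose that $\theta\ge\theta_1=\theta_0-10\delta$ on $Y$. Since $\kappa\cos\theta$ decreases with $\theta$, for $y_l\in Y$ we get
\begin{equation}\label{compare}
F_n\le\kappa\Big(\cos\theta_1\sum\eta_l^2-\sum\eta_{l-1}\eta_l\Big)+C\sum\big(\eta_l^4+|y_l-y_{l-1}|^2\big)-\sum V(\tilde y_l).
\end{equation}
Choose $n\in\mathcal N$ with $\eps_0/20\le n\delta\le\eps_0/10$. Then $n\theta_1/\pi$ has the same integer part as $2n\rho$, and its distance from $\Z$ is at least $\eps_0/2$. The quadratic form in (\ref{compare}) thus has $\mu_n-1$ negative modes. On their span, with $\eta_l=\sum\hat\eta_m\cos(\pi ml/n)$, it is at most $-c\|\eta\|^2$, where
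\[
\|\eta\|^2=\sum(1+|m-m_*|)\,\hat\eta_m^2
\]
and $m_*$ is the mode nearest to resonance. The Hausdorff--Young and H\"older inequalities give
\[
\sum\eta_l^4\le Cn\Big(\sum|\hat\eta_m|^{4/3}\Big)^3\le Cn\|\eta\|^4,\qquad\max|\eta_l|\le C\|\eta\|\sqrt{\log n}.
\]

3. Let $\mathcal D=Y\times\{\|\eta\|^2\le C_2r^2/n\}$, and let $y_*$ be the right end of $Y$. Define $f(y,\eta,t)$ by $y_l=y+\psi_l(t)(y_*-y)$ and $\xi_l=\eta_l+R_l$. Since $r\to0$, for small $\delta$ we have
\[
F_n\circ f\le-\frac c2\|\eta\|^2+\frac{C_3r^2}n-\sum V(\tilde y_l).
\]
Here $C_3$ is independent of $C_1$ and $C_2$, and the middle term is absent for $t=0$. If $C_2>2C_3/c$, the right side is negative where $\|\eta\|^2=C_2r^2/n$.

If $t=1$ or $y\in\partial Y$, a third of the $y_l$ lie in $\partial Y$. As $\tilde y_l-y_l=o(r\delta^{1/3})$, we then have $\sum V(\tilde y_l)\ge nE/4=C_1(n\delta)^2r^2/(4n)$. This exceeds $C_3r^2/n$ if $C_1$ is large. So $f$ contradicts Lemma~\ref{filling}.
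\end{proof}

Fix such a $C_1$. By Dirichlet's theorem there are reduced fractions $m_0/n_0$, with arbitrarily large $n_0$, such that $|2\rho-m_0/n_0|<n_0^{-2}$.

\begin{lemma}\label{twist}
If $\delta=n_0^{-2}$ is small enough, then $\min_Y\theta\ge\theta_0-10\delta$.
\end{lemma}
\begin{proof}
Suppose not. We construct critical points of $F_n$ that violate (\ref{isolated}). All estimates are for $\delta\to0$.

1. \emph{The return map.} The function $h$ generates a symplectic map $\Phi$. Critical points of $F_n$ are the orbits of $\Phi$ of length $n$ with zero momentum at both ends. We have $\Phi=\Psi\circ\Phi_0\circ\Psi$, where $\Phi_0$ is generated by $h_0$ and $\Psi$ is the time-$\frac12$ map of the Hamiltonian $V(\tilde y)$.

Let $p_\xi,p$ be conjugate to $\xi,y$ in (\ref{quad}), and put $z=\xi+ip_\xi$ and $I=|z|^2/2$. Write $\Phi_0=X\circ\Phi_1\circ X$, where $X$ is the time-$\frac12$ map of $\theta(y)I+p^2/(4\Gamma_{22}(y))$. The map $\Phi_1$ is reversible and tangent to the identity along $\{z=p=0\}$. Its midpoint generating function is therefore of order three in $(z,p)$, and is even under $(z,y,p)\mapsto(\bar z,y,-p)$.

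We apply two steps of Birkhoff's normalization, with coefficients depending on $y$. Since $e^{ik\theta(y)}\ne1$ for $1\le k\le4$, conjugation by flows of odd Hamiltonians removes the monomials of degree $3$ and $4$ with unequal powers of $z$ and $\bar z$. These flows preserve the set $\{\im z=p=0\}$ of zero momentum. The even monomials that remain are $I^2$, $Ip^2$ and $p^4$. In the new coordinates $\Phi_0$ has the form
\begin{equation}\label{nf}
\begin{split}
y&\mapsto y+O(|p|+I),\\
p&\mapsto p-\theta'(y)I+O(I^2+p^2),\\
z&\mapsto e^{-i(\theta(y)+\beta(y)I)}z+O(|z||p|+I^2+p^4),
\end{split}
\end{equation}
with $\beta$ smooth. We still have $\tilde y=y+O(|z|+|p|)$. The map $\Psi$ changes $y$ and $z$ by $O(|V'(\tilde y)|)$, and changes $p$ by $-\frac12V'(\tilde y)\big(1+O(|z|+|p|+|V'(\tilde y)|)\big)$.

2. \emph{Bounds on derivatives.} After a reflection of $y$, the minimum of $\theta$ on $Y\cap\{y\ge0\}$ is less than $\theta_0-10\delta$. Let it be attained at $\ell\le2r$, and put $\Theta=\max_{[0,\ell]}|\theta-\theta_0|$.

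From $V=O(y^4)$ and (\ref{scale}) we get $r\ge c\delta$ and $E\ge c\delta^4$. Both $r_+$ and $\ell$ are at least $r\delta^{o(1)}$. Indeed, $r_+\sim r/2$ if $V$ vanishes to finite order, and $r_+\ge\delta^{o(1)}$ if $V$ is flat. Similarly $\ell\ge r_+$ if $\theta-\theta_0$ vanishes to finite order, and $\ell\ge\delta^{o(1)}$ if it is flat.

Now compare $V$ and $\theta-\theta_0$ with their Taylor polynomials of high degree on intervals of length $r\delta^\eps$, for any fixed small $\eps>0$. The remainders are negligible, and norms on polynomials of fixed degree are equivalent. The bounds $V\le E$ on $[0,r_+]$ and $|\theta-\theta_0|\le\Theta$ on $[0,\ell]$ thus give
\[
|V^{(k)}|\le\delta^{-o(1)}Er^{-k},\qquad|\theta^{(k)}|\le\delta^{-o(1)}\Theta r^{-k}\qquad\text{on }[0,\ell],\quad k=1,2.
\]
In particular $V(\ell)\le2E$. Define $\Delta$, $M$ and an interval $\mathcal W$ of length $\Delta$ by
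\[
\begin{array}{llll}
\Delta=\delta,&M=\delta^{-1/50},&\mathcal W=\theta_0-[5\delta,6\delta],&\text{if }\Theta\le\delta^{0.99},\\[2pt]
\Delta=\Theta/10,&M=\delta^{-1/2000},&\mathcal W=\theta(\ell)+[4\Delta,5\Delta],&\text{if }\Theta>\delta^{0.99}.
\end{array}
\]
In both cases $\Delta\ge\delta$, and within $[0,\ell]$ the function $\theta$ falls from $\max\mathcal W+4\Delta$ to $\min\mathcal W-4\Delta$. Moreover
\begin{equation}\label{der}
|V^{(k)}|\le MEr^{-k},\qquad|\theta^{(k)}|\le M\Delta r^{-k},\qquad k=1,2.
\end{equation}

3. \emph{Choice of a resonance.} Every subinterval of $\mathcal W$ of length $\Delta M^{-3}$ contains a number $\lambda=\pi m/n$ with
\begin{equation}\label{n}
n\le\delta^{-1}M^{-10},\qquad n\Delta\le4M^3.
\end{equation}
In the second case take $n=\lceil\pi M^3/\Delta\rceil$. In the first case choose $m_1,n_1$ with $m_0n_1-m_1n_0=1$, put $k=\lfloor\sqrt{n_0}\rfloor$, and use
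\[
\frac mn=\frac{lm_0+km_1}{ln_0+kn_1}=\frac{m_0}{n_0}-\delta\,\frac{kn_0}n,\qquad l\in\Z,\quad\frac{kn_0}4\le n\le2kn_0.
\]
These fractions have $n\le2\delta^{-3/4}$. They cover $m_0/n_0-[\delta/2,4\delta]$, which contains $\mathcal W/\pi$, with gaps $O(\delta^{5/4})$.

Put
\[
I_0=10E/\Delta=O(r^2\delta),\qquad\zeta_0=\sqrt{2I_0},\qquad\omega=\theta+\beta I_0,
\]
\[
\mathcal B=\Big\{y\in[0,\ell]:\ |\omega'(y)|\le\frac{V'(y)}{I_0}+\frac\Delta{100r}\Big\}.
\]
Divide $[0,\ell]$ into $\lceil M^2\rceil$ equal intervals. By (\ref{der}), $\omega'$ and $V'/I_0$ vary by $o(\Delta/r)$ on each of them. The total variation of $\omega$ on those that meet $\mathcal B$ is thus at most $V(\ell)/I_0+\Delta/50+o(\Delta)<\Delta/4$. So $\omega(\mathcal B)$ is covered by $\lceil M^2\rceil$ intervals of total length less than $\Delta/4$. We can therefore choose $\lambda=\pi m/n\in\mathcal W$ satisfying (\ref{n}) and
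\begin{equation}\label{regular}
\operatorname{dist}(\lambda,\omega(\mathcal B))\ge\Delta M^{-3}.
\end{equation}

Let $\Delta'=\min\{\Delta,1/n\}$. Then $\Delta'\ge\delta$ and $\Delta'\ge\Delta/(4M^3)$. Inside the fall of $\theta$ choose $y_-<y_+$ with $\omega(y_\mp)=\lambda\pm\Delta'$ and $|\omega-\lambda|\le\Delta'$ in between. By (\ref{der}), $[y_-,y_+]$ has distance at least $r/M$ from $0$ and from $\ell$.

4. \emph{Shooting.} For $(\zeta,y)$ in the rectangle $[-\zeta_0,\zeta_0]\times[y_-,y_+]$, follow the orbit $(z_l,y_l,p_l)$ of $(\zeta,y,0)$ under $\Phi$ for $n$ steps. Let $S$ be half the sum of the values $V'(\tilde y)$ at the $2n$ applications of $\Psi$. Both $V'$ and $\theta'I_0$ are $O(Mr\delta^2)$, and $cr\delta\le\zeta_0\le Cr\delta^{1/2}$. Hence (\ref{nf}), (\ref{n}) and induction on $l$ give
\begin{equation}\label{apriori}
|z_l|\le2\zeta_0,\qquad S+|p_l|=O(r\delta M^{-9}),\qquad|y_l-y|+|\tilde y_l-y|=O(rM^{-10}),
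\end{equation}
also at the intermediate points. In particular $y_l$ and $\tilde y_l$ stay in $(0,\ell)$, and all terms of $S$ are positive.

Consider first the sides $y=y_\mp$. Let $z_*$ and $p_*$ be the maxima of $|z|$ and $|p|$ along the orbit. Each rotation angle in (\ref{nf}) is $\lambda\pm\Delta'+o(\Delta')$, so
\[
z_n=\zeta e^{-in(\lambda\pm\Delta')}\big(1+o(n\Delta')\big)+O(S+p_*).
\]
Suppose that $\im z_n=0$. Since $n\lambda\in\pi\Z$ and $n\Delta'\le1$, we get $z_*\le C(S+p_*)/(n\Delta')$. The total change of $p$ due to $\Phi_0$ is then at most
\[
Cn\Big(\frac{M\Delta}rz_*^2+p_*^2\Big)\le C\big(M^4\delta^{1/2}+np_*\big)(S+p_*)=o(S+p_*).
\]
It follows that $p_*\le(1+o(1))S$ and $p_n=-(1+o(1))S$. So on these sides $\im z_n=0$ implies $p_n<0$.

Consider next the sides $\zeta=\pm\zeta_0$. Here $V'/\zeta_0=O(M\delta\sqrt\Delta)$, and the relative error in $z$ at each step is $O(\Delta M^{-9})$. By (\ref{n}), $I=I_0(1+O(M^{-6}))$ along the orbit. Using (\ref{der}) and (\ref{apriori}) we obtain
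\[
\arg\frac{z_n}\zeta=-n\big(\omega(y)+O(\Delta M^{-6})\big),\qquad
p_n=-nI_0\Big(\omega'(y)+\frac{V'(y)}{I_0}+o\Big(\frac\Delta r\Big)\Big).
\]
Outside the set $\{|\omega-\lambda|<\Delta M^{-4}\}$, the sign of $\im z_n$ is therefore that of $(-1)^{m+1}\zeta(\omega-\lambda)$. This set contains neither $y_-$ nor $y_+$, and by (\ref{regular}) it does not meet $\mathcal B$. On each of its components $\omega$ is strictly monotone, and $p_n$ has the sign of $-\omega'$.

5. \emph{Conclusion.} The vector $(p_n,\im z_n)$ does not vanish on the boundary of the rectangle. It meets the half line $\{p_n>0,\ \im z_n=0\}$ only on the sides $\zeta=\pm\zeta_0$, over the components where $\omega$ decreases. There is at least one such component, because $\omega(y_-)>\lambda>\omega(y_+)$. Each gives one net crossing on each of the two sides. All these crossings have the same direction, since passing from one side to the other reverses both $\zeta$ and the direction of travel.

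The winding number is thus nonzero, and $p_n=\im z_n=0$ at some point of the rectangle. This is a critical point of $F_n$ with $q_0\ne0$ and $\max|q_l|=O(r)$, contrary to (\ref{isolated}).
\end{proof}

Lemmas~\ref{drop} and \ref{twist} are incompatible, so the number of brake orbits cannot be finite. This proves Theorem~\ref{crit}. By Lemma~\ref{reduction}, a system with at most two brake orbits would have infinitely many, and Theorem~\ref{main} follows. \qed

\begin{remark}
The dimension enters decisively in (\ref{count}). Only one degree lies between those of minima and maxima, so the Euler characteristic determines the number of classes in it. With more degrees of freedom there are several intermediate degrees, and the argument does not bound their contribution.
\end{remark}

\section{Examples}\label{s:ex}

The first example shows that Theorem~\ref{main} is sharp. Take the Euclidean metric and
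\[
U(x)=1-\tfrac12(\omega_1^2x_1^2+\omega_2^2x_2^2+\omega_3^2x_3^2),
\]
with pairwise irrational ratios of the frequencies. The only brake orbits lie on the three axes. The one on the $l$-th axis has
\[
i_k^\pm=j_k^\pm=2+\sum_{m\ne l}\lfloor k\omega_m/\omega_l\rfloor.
\]
If $\omega_1$ is much larger than the other frequencies, two of the orbits have very large index already for $k=1$. All critical points of low index are then iterates of the fast orbit. This is why the proof works at high levels of the action.

\smallskip
The second example is the spatial version of a potential considered in \cite{FGN}:
\[
U(x)=\tfrac12\sum_{l=1}^3(1-c_l^2x_l^2)^2-1,\qquad c_l>0.
\]
The component $\Omega$ that contains the origin is star-shaped and lies in the box $\{|x_l|<1/c_l\}$. Its boundary contains six hyperbolic critical points, the centers of the faces of the box. For the Euclidean metric the three axes carry heteroclinic orbits rather than periodic ones. Theorem~\ref{main} gives three periodic brake orbits at this critical energy for every smooth Riemannian metric, whether or not it respects the symmetries of $U$.

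\smallskip
Finally we illustrate Theorem~\ref{crit}. Take the Euclidean metric and
\[
U(x)=\tfrac12(1-x_1^2-\rho^2x_2^2)-V(x_3)f_1(x)+x_2^2f_2(x),
\]
where $\rho\in(0,1)$ is irrational, $V(0)=V''(0)=0$ and $V>0$ elsewhere. Assume that $f_1>0$ and $f_2=0$ on the $x_1$-axis, and that the well containing the origin satisfies $\mathbf H$ and $\mathbf H_1$. Along the orbit $(\cos t,0,0)$ the normal equations are $\ddot x_2+\rho^2x_2=0$ and $\ddot x_3=0$, so (\ref{growth}) holds. The reduced function of each iterate is, up to its critical value, $-cV(y)(1+o(1))+O(V'(y)^2)$ with $c>0$. Since $V'^2=o(V)$, the orbit is maximal. Hence there are infinitely many brake orbits, however flat $V$ is and whatever the couplings $f_1$ and $f_2$ are.

\end{document}
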